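\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amscd}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\PB}{\mathrm{PB}}

\begin{document}

\title{On $\sigma$-fragmentable spaces without Kadec norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in ZFC, a twisted sum of $c_0$ and a space with a Kadec norm that admits no equivalent Kadec norm. This settles in the negative both the three-space problem for Kadec renormings and the question of whether every $\sigma$-fragmentable Banach space has such a renorming.
\end{abstract}

\maketitle

\section{Kadec renormings}

A norm on a real Banach space is a \emph{Kadec norm} if the weak and norm topologies agree on its unit sphere. It is a \emph{Kadec--Klee norm} if the two topologies have the same convergent sequences there.

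Two topological conditions have been studied as possible characterizations of the spaces with an equivalent Kadec norm. A space $X$ has the \emph{JNR property}, or is \emph{descriptive}, if for every $\varepsilon>0$ it is the union of a sequence of sets $X_n$ such that each $x\in X_n$ has a weak neighbourhood $U$ with $\diam(U\cap X_n)\le\varepsilon$. It is \emph{$\sigma$-fragmentable} if one only requires every nonempty subset of each $X_n$ to have a nonempty relatively weakly open subset of diameter at most $\varepsilon$. The earlier results closest to ours are the following (see \cite{dgz,motv} for background).

\begin{enumerate}
\item Locally uniformly rotund (LUR) norms are Kadec norms. So all separable spaces, and all weakly compactly generated spaces, have Kadec renormings \cite{dgz}. The space $\ell_\infty$ has none.

\item A Kadec norm implies the JNR property, which implies $\sigma$-fragmentability \cite{jnr1,jnr2,hansell}. If $X$ has the JNR property, then its weak and norm Borel sets coincide, and $X$ is a Borel subset of $(X^{**},w^*)$ \cite{oncina,raja}. For Kadec norms this goes back to \cite{edgar}.

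\item Raja \cite{raja} proved that the JNR property is equivalent to the existence of a function with the main features of an equivalent Kadec norm, except convexity. See also \cite{foor}.

\item Haydon \cite{haydon} proved that, for a tree $T$, the space $C_0(T)$ is $\sigma$-fragmentable if and only if it has a Kadec renorming.

\item Under additional set-theoretic hypotheses, Marciszewski and Pol \cite{mp} found spaces whose weak and norm Borel sets coincide but which fail the JNR property.

\item LUR renormability \cite{gtwz} and $\sigma$-fragmentability \cite{rib} are three-space properties. Moreover, $X$ has a Kadec renorming if a subspace $Y$ has one and $X/Y$ has a LUR renorming (see \cite{cg,motv}).
\end{enumerate}

These results lead to two questions which, to the best of our knowledge, have remained open. The first comes from the work of Jayne, Namioka and Rogers: must a $\sigma$-fragmentable space, or at least a space with the JNR property, have a Kadec renorming? The second is whether Kadec renormability is a three-space property. We answer both negatively with a single example, which also shows that Kadec renormability is not a Lipschitz invariant. Whether $\sigma$-fragmentability implies the JNR property is not decided here.

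Our example is a twisted sum, like the one used by Castillo and Papini \cite{cp} to separate polyhedral $\mathcal L_\infty$-spaces from Lindenstrauss spaces. In both cases one pulls back an exact sequence along an operator designed so that an obstruction to renorming is present on every piece of the quotient. The good property of the resulting space is then read off the diagram. Their pieces are the subspaces of $c_0$, and ours are the cones of a tree.

We borrow two devices from Haydon \cite{haydon90,haydon}: stabilizing a monotone function attached to a norm, and averaging over the branches of a dyadic tree. The new ingredient is a labelling of the branches. It makes one coordinate of $c_0$, which can be chosen freely, survive the averaging.

\section{Preliminaries}

A norm $|\cdot|$ is Kadec exactly when every net with $x_i\to x$ weakly and $|x_i|\to|x|$ converges in norm. It is Kadec--Klee exactly when this holds for sequences. Since norms are weakly lower semicontinuous, the $\ell_1$-sum of two Kadec norms is a Kadec norm.

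\medskip

By a \emph{tree} we shall mean a nonempty set $T$ of sequences of zeros and ones, of countable ordinal length, that is closed under taking initial segments. We write $s\le t$ if $t$ extends $s$. We denote by $s\wedge t$ the longest common initial segment of $s$ and $t$, and by $st$ their concatenation. Let $\chi_t$ be the indicator function of $[0,t]=\{s:s\le t\}$. The closed linear span of these functions in $\ell_\infty(T)$ is $C_0(T)$, the space of continuous functions vanishing at infinity for the interval topology of $T$. This topology is locally compact and scattered.

Haydon \cite{haydon} proved that \emph{$C_0(T)$ has an equivalent Kadec norm whenever $T$ is finitely branching}, that is, whenever each node has finitely many immediate successors. All our trees are of this kind, since a node has at most two immediate successors.

\medskip

Let $\pi:B\to B/Y$ be a quotient map and let $\Theta:Z\to B/Y$ be an operator. Their pull-back is
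$$\PB=\{(z,b)\in Z\oplus_\infty B:\Theta z=\pi b\}.$$
Together with the two coordinate projections, it forms a commutative diagram with exact rows
\begin{equation}\label{pb}
\begin{CD}
0@>>>Y@>>>B@>\pi>>B/Y@>>>0\\
@.@|@AAA@AA\Theta A\\
0@>>>Y@>>>\PB@>q>>Z@>>>0.
\end{CD}
\end{equation}
The positive properties of our examples come from the lower row, through the next lemma. Its proof is the usual selection argument for three-space problems (compare \cite{gtwz,rib,motv}), and we claim no novelty for it.

\begin{lemma}\label{jnr}
Let $0\to Y\to X\stackrel{q}{\to}Z\to0$ be an exact sequence. If $Y$ and $Z$ have equivalent Kadec norms, then $X$ has the JNR property.
\end{lemma}

\begin{proof}
Let $|\cdot|_Y$ and $|\cdot|_Z$ be the Kadec norms. By the Bartle--Graves theorem, $q$ has a continuous right inverse $s$. Put
$$\Phi(x)=\big(|qx|_Z,\ |x-sqx|_Y\big)\in\R^2.$$
Suppose that a net satisfies $x_i\to x$ weakly and $\Phi(x_i)\to\Phi(x)$. Then $qx_i\to qx$ in norm, and hence $sqx_i\to sqx$ in norm. It follows that $x_i-sqx_i\to x-sqx$ weakly in $Y$, and the second coordinate of $\Phi$ turns this into norm convergence. Therefore $x_i\to x$ in norm.

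Now fix $\varepsilon>0$ and a countable base $(I_n)$ of $\R^2$. Let $X_n$ be the set of those $x\in\Phi^{-1}(I_n)$ having a weak neighbourhood $U$ with $\diam(U\cap\Phi^{-1}(I_n))\le\varepsilon$. It suffices to show that these sets cover $X$. Suppose that $x$ lies in none of them. For every weak neighbourhood $U$ of $x$ and every $I_n\ni\Phi(x)$, choose a point of $U\cap\Phi^{-1}(I_n)$ at distance greater than $\varepsilon/2$ from $x$. These points form a net contradicting the previous paragraph.
\end{proof}

\section{A $\sigma$-fragmentable space with no Kadec renorming}

\begin{theorem}\label{main}
There are a finitely branching tree $T$ and an exact sequence
$$\begin{CD}0@>>>c_0@>>>X@>q>>C_0(T)@>>>0\end{CD}$$
such that $X$ has no equivalent Kadec--Klee norm, and hence no equivalent Kadec norm. Moreover, $X$ has the JNR property, is Lipschitz isomorphic to a space with a Kadec norm, and is isometric to $C_0(L)$ for a scattered locally compact space $L$.
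\end{theorem}

\begin{proof}
\emph{The tree.} Consider the countably many pairs $(k,G)$ with $G\subset\N$ finite and $k\in\N\setminus G$. To each pair assign a countable dense subset of the Cantor set $2^\omega$, with different pairs receiving disjoint sets. Let $Q$ be the union of these sets. For $\beta\in Q$, let $(k(\beta),G(\beta))$ be the pair whose set contains $\beta$. For every infinite $R\subset\N$, fix a partition of $R$ into infinite sets $P_\beta(R)$, $\beta\in Q$.

By recursion on $\xi<\omega_1$, we decide which sequences $\lambda$ of length $\omega\cdot\xi$ belong to a set $\Lambda$. At the same time we attach an infinite set $R_\lambda\subset\N$ to each $\lambda\in\Lambda$.
\begin{itemize}
\item The empty sequence belongs to $\Lambda$, and $R_\emptyset=\N$.
\item The members of $\Lambda$ of length $\omega\cdot(\xi+1)$ are the sequences $\lambda\beta$, where $\lambda\in\Lambda$ has length $\omega\cdot\xi$, and $\beta\in Q$ satisfies $G(\beta)\cup\{k(\beta)\}\subset R_\lambda$. We set
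$$R_{\lambda\beta}=G(\beta)\cup\big(P_\beta(R_\lambda)\setminus\{k(\beta)\}\big),$$
and we give $\lambda\beta$ the \emph{label} $\ell(\lambda\beta)=k(\beta)$.
\item Let $\xi$ be a limit ordinal. A sequence $\lambda$ of length $\omega\cdot\xi$ belongs to $\Lambda$ if its initial segments $\nu$ of lengths $\omega\cdot\eta$, $\eta<\xi$, all belong to $\Lambda$, and the intersection of their sets $R_\nu$ is infinite. That intersection is $R_\lambda$. These sequences have no label.
\end{itemize}

Let $T$ be the tree of all initial segments of members of $\Lambda$. By density, $T$ consists of all the sequences $\lambda\sigma$ with $\lambda\in\Lambda$ and $\sigma$ finite. The sets $R_\lambda$ decrease as $\lambda$ increases, and the construction gives
\begin{equation}\label{label}
\ell(s)\in R_\lambda\setminus R_s\qquad\text{whenever $\lambda\in\Lambda$ and $s>\lambda$ is labelled.}
\end{equation}
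In particular, distinct comparable nodes never have the same label. For $t\in T$, let $A_t$ be the set of labels occurring in $[0,t]$. We shall need the following fact.

\begin{quote}
$(*)$ Given $t,u\in T$, only finitely many integers are labels of two different nodes of $[0,t]\cup[0,u]$.
\end{quote}

Indeed, two such nodes are incomparable, so we may call them $s\le t$ and $s'\le u$, and both lie strictly above $t\wedge u$. Write $t\wedge u=\lambda\sigma$ with $\lambda\in\Lambda$ and $\sigma$ finite. Then $\lambda\beta\le s$ and $\lambda\beta'\le s'$ for some $\beta\ne\beta'$ in $Q$, which depend only on $t$ and $u$. By \eqref{label}, the common label lies in both
$$\{k(\beta)\}\cup G(\beta)\cup P_\beta(R_\lambda)\quad\text{and}\quad\{k(\beta')\}\cup G(\beta')\cup P_{\beta'}(R_\lambda).$$
These two sets have finite intersection, which proves $(*)$.

\medskip

\emph{The pull-back.} Adapting the lifting of Aharoni and Lindenstrauss \cite{al}, define $\Omega:C_0(T)\to\ell_\infty$ by
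$$\Omega f(k)=\sup_{\ell(s)=k}f^+(s)-\sup_{\ell(s)=k}f^-(s).$$
Then $\|\Omega f\|\le\|f\|$ and $\|\Omega f-\Omega g\|\le2\|f-g\|$.

Let $f=\sum_ia_i\chi_{t_i}$ be a finite linear combination. Each $[0,t_i]$ contains at most one node with a given label, so
$$\sum_ia_i\one_{A_{t_i}}(k)=\sum_{\ell(s)=k}f(s)\qquad(k\in\N).$$
By $(*)$, for all but finitely many $k$ the sum on the right has at most one nonzero term, and then it equals $\Omega f(k)$. Thus $\Omega f-\sum_ia_i\one_{A_{t_i}}$ has finite support.

Let $\pi:\ell_\infty\to\ell_\infty/c_0$ be the quotient map. We have just seen that the continuous map $\Theta=\pi\Omega$ is linear on a dense subspace, so it is an operator. Form the pull-back
$$
\begin{CD}
0@>>>c_0@>>>\ell_\infty@>\pi>>\ell_\infty/c_0@>>>0\\
@.@|@AAA@AA\Theta A\\
0@>>>c_0@>>>X@>q>>C_0(T)@>>>0,
\end{CD}
$$
that is,
$$X=\{(f,y)\in C_0(T)\oplus_\infty\ell_\infty:\ y-\Omega f\in c_0\}.$$
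We view $X$ as a space of bounded functions on the disjoint union $T\sqcup\N$, with the supremum norm $\|\cdot\|$. It is the closed linear span of the unit vectors $e_k$ of $c_0$ and the functions
$$x_t=(\chi_t,\one_{A_t}),\qquad t\in T.$$

By Haydon's theorem and Lemma \ref{jnr}, $X$ has the JNR property. The map $(f,y)\mapsto(f,y-\Omega f)$ is a Lipschitz isomorphism of $X$ onto $C_0(T)\oplus c_0$, which has an equivalent Kadec norm.

By $(*)$, the function $x_tx_u-x_{t\wedge u}$ is supported on a finite subset of $\N$. Hence $X$ is a closed subalgebra of $\ell_\infty(T\sqcup\N)$, and so $X=C_0(L)$ for a locally compact space $L$. The ideal $c_0$ and the quotient algebra $C_0(T)$ split $L$ into an open copy of $\N$ and a closed copy of $T$. Thus $L$ is scattered.

\medskip

\emph{Stabilizing a norm.} Let $|\cdot|$ be any equivalent norm on $X$. We may assume that $\|x\|\le|x|\le M\|x\|$ for all $x$.

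Call $p=(\lambda,F)$ a \emph{position} if $\lambda\in\Lambda$ and $F$ is a finite subset of $R_\lambda$. Order the positions by declaring $(\lambda,F)\le(\lambda',F')$ if $\lambda\le\lambda'$ and $F\subset F'$. For $p=(\lambda,F)$, set
\begin{align*}
W_p&=\{t\in T:t>\lambda\}\sqcup(R_\lambda\setminus F),\\
S_p&=\{x\in X:\ x=x_\lambda\text{ outside }W_p\},\\
\mu(p)&=\inf\{|x|:x\in S_p\}.
\end{align*}
Since $x_\lambda\in S_p$, we have $\mu(p)\le M$.

Suppose that $p=(\lambda,F)\le p'=(\lambda',F')$. Then $W_{p'}\subset W_p$. By \eqref{label}, the function $x_{\lambda'}-x_\lambda$ is supported on $\{t:t>\lambda\}\sqcup(R_\lambda\setminus R_{\lambda'})$. This set is contained in $W_p$, because $F\subset F'\subset R_{\lambda'}$. Therefore $S_{p'}\subset S_p$, and $\mu$ is nondecreasing.

Choose positions $p_n=(\lambda_n,F_n)$, with $p_1\le p_2\le\cdots$, such that $F_n$ has at least $n$ elements and
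$$\mu(p_{n+1})\ge\sup\{\mu(p):p\ge p_n\}-\frac1n.$$
The two requirements are compatible, since enlarging the finite set does not decrease $\mu$. Writing $c=\lim_n\mu(p_n)$, we obtain
\begin{equation}\label{stable}
\mu(p)\le c+\frac1n\qquad\text{for all }p\ge p_n.
\end{equation}

Let $\lambda$ be the union of the sequences $\lambda_n$. The infinite set $\bigcup_mF_m$ is contained in every $R_{\lambda_n}$. Hence $\lambda\in\Lambda$, and $F_n\subset R_\lambda$ for all $n$.

If $\sigma$ is a nonempty finite sequence and $\sigma^-$ is its immediate predecessor, then $\one_{\{\lambda\sigma\}}=x_{\lambda\sigma}-x_{\lambda\sigma^-}$ belongs to $X$. So the norm convergent series
\begin{equation}\label{w}
w=x_\lambda+\sum_{j=1}^\infty2^{-j}\sum_{\sigma\in\{0,1\}^j}\one_{\{\lambda\sigma\}}
\end{equation}
defines an element of $X$. For every $n$ we have $w\in S_{(\lambda,F_n)}\subset S_{p_n}$. Consequently
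\begin{equation}\label{lower}
|w|\ge c.
\end{equation}

\medskip

\emph{Averaging.} Pick distinct integers $k_n\in R_\lambda\setminus F_n$. We claim that
\begin{equation}\label{upper}
|w+e_{k_n}|\le c+\frac2n\qquad(n\in\N).
\end{equation}

Fix $n$ and $m$. For each $\sigma\in\{0,1\}^m$, choose $\beta_\sigma\in Q$ extending $\sigma$ with $k(\beta_\sigma)=k_n$ and $G(\beta_\sigma)=F_n$. Then $p_\sigma=(\lambda\beta_\sigma,F_n)$ is a position, and $p_\sigma\ge p_n$. By \eqref{stable}, there is
$$z_\sigma=x_{\lambda\beta_\sigma}+g_\sigma\in S_{p_\sigma}\qquad\text{with}\qquad|z_\sigma|\le c+\frac2n.$$
The function $g_\sigma$ satisfies $\|g_\sigma\|\le M+3$ and is supported on
$$W_{p_\sigma}\subset\{t:t>\lambda\beta_\sigma\}\sqcup P_{\beta_\sigma}(R_\lambda).$$
These $2^m$ sets are pairwise disjoint, so
$$\Big\|2^{-m}\sum_\sigma g_\sigma\Big\|\le(M+3)2^{-m}.$$

All the nodes $\lambda\beta_\sigma$ have the same label $k_n$. Therefore
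$$2^{-m}\sum_\sigma x_{\lambda\beta_\sigma}=x_\lambda+e_{k_n}+h_m,\qquad\text{where}\quad h_m=2^{-m}\sum_\sigma\one_{\{t:\ \lambda<t\le\lambda\beta_\sigma\}}.$$
At each node $\lambda\tau$ with $\tau$ of length $j\in\{1,\dots,m\}$, both $h_m$ and $w-x_\lambda$ take the value $2^{-j}$. At every other point, both take values in $[0,2^{-m}]$. It follows that
$$\Big\|2^{-m}\sum_\sigma z_\sigma-(w+e_{k_n})\Big\|\le(M+4)2^{-m}.$$
By convexity, $|2^{-m}\sum_\sigma z_\sigma|\le c+2/n$. Letting $m\to\infty$ proves \eqref{upper}.

The sequence $(w+e_{k_n})$ converges weakly to $w$. Weak lower semicontinuity of the norm, together with \eqref{lower} and \eqref{upper}, gives
$$c\le|w|\le\liminf_n|w+e_{k_n}|\le\limsup_n|w+e_{k_n}|\le c.$$
So $|w+e_{k_n}|\to|w|$, although $|e_{k_n}|\ge1$ for all $n$. Hence $|\cdot|$ is not a Kadec--Klee norm.
\end{proof}

Both ends of the sequence in Theorem \ref{main} have Kadec renormings. Thus neither Kadec nor Kadec--Klee renormability is a three-space property, even when the subspace is $c_0$. The space $X$ is $\sigma$-fragmentable, and it shows that convexity cannot be added to Raja's theorem, nor can Haydon's equivalence be extended from trees to all scattered spaces. By item (2) of Section 1, $X$ is also a ZFC example of a space without Kadec renormings that is Borel in its bidual and has the same weak and norm Borel sets.

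\section{A $\sigma$-fragmentable space with a ball in every sphere}

If the subspace is allowed to be nonseparable, the Kadec property can be made to fail more drastically. We attach one copy of a separable space $E$ to each limit node of a tree, and twist the $c_0$-sum of these copies.

\begin{proposition}
For every separable Banach space $E$ there is a Banach space $X_E$ with the JNR property such that every equivalent norm on $X_E$ is constant on a translate of the unit ball of some isometric copy of $E$.
\end{proposition}

\begin{proof}
Now let $T$ be the tree of all sequences of zeros and ones of countable length. Let $\Lambda$ be the set of its nodes whose length is zero or a limit ordinal. Eventual agreement partitions $2^\omega$ into continuum many dense classes, and $B_E$ has cardinality at most the continuum. So there is a surjection $\kappa:2^\omega\to B_E$ all of whose fibres are dense.

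For $t\in T$, define $a_t\in\ell_\infty(\Lambda,E)$ as follows. If $\lambda\beta\le t$ for some $\beta\in2^\omega$, put $a_t(\lambda)=\kappa(\beta)$. Otherwise put $a_t(\lambda)=0$. For a finite linear combination $f=\sum_ir_i\chi_{t_i}$, we have
$$\sum_ir_ia_{t_i}(\lambda)=\sum_{\beta\in2^\omega}f(\lambda\beta)\,\kappa(\beta)\qquad(\lambda\in\Lambda).$$
The sum on the right can have two nonzero terms only if some $t_i\wedge t_j$ equals $\lambda\sigma$ with $\sigma$ finite. This happens for only finitely many $\lambda$. Hence $\sum_ir_ia_{t_i}$ lies within distance $\|f\|$ of $c_0(\Lambda,E)$.

It follows that $\chi_t\mapsto a_t+c_0(\Lambda,E)$ extends to an operator from $C_0(T)$ into $\ell_\infty(\Lambda,E)/c_0(\Lambda,E)$. The pull-back \eqref{pb} along this operator is an exact sequence
$$\begin{CD}0@>>>c_0(\Lambda,E)@>>>X_E@>>>C_0(T)@>>>0.\end{CD}$$
The space $c_0(\Lambda,E)$ is weakly compactly generated, so it has a Kadec renorming. By Haydon's theorem and Lemma \ref{jnr}, $X_E$ has the JNR property.

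We view the elements of $X_E$ as functions on the disjoint union $T\sqcup\Lambda$, scalar-valued on $T$ and $E$-valued on $\Lambda$. Put $x_t=(\chi_t,a_t)$, and let $j_\lambda:E\to c_0(\Lambda,E)\subset X_E$ be the embedding onto the coordinate $\lambda$. Given an equivalent norm $|\cdot|$, define for $\lambda\in\Lambda$
\begin{align*}
W_\lambda&=\{t\in T:t>\lambda\}\sqcup\{\nu\in\Lambda:\nu\ge\lambda\},\\
S_\lambda&=\{x\in X_E:\ x=x_\lambda\text{ outside }W_\lambda\},\\
\mu(\lambda)&=\inf\{|x|:x\in S_\lambda\}.
\end{align*}
The sets $S_\lambda$ decrease as $\lambda$ increases, so $\mu$ is bounded and nondecreasing. Choose $\lambda_1\le\lambda_2\le\cdots$ in $\Lambda$ with $\mu(\lambda_{n+1})\ge\sup_{\nu\ge\lambda_n}\mu(\nu)-1/n$, and let $\lambda\in\Lambda$ be their union. Then $\mu$ takes a constant value $c$ on $\{\nu\in\Lambda:\nu\ge\lambda\}$. Define $w$ by \eqref{w}.

Fix $u\in B_E$ and $m\in\N$. For each $\sigma\in\{0,1\}^m$, choose $\beta_\sigma$ extending $\sigma$ with $\kappa(\beta_\sigma)=u$. Choose also $z_\sigma\in S_{\lambda\beta_\sigma}$ with $|z_\sigma|\le c+1/m$. The differences $z_\sigma-x_{\lambda\beta_\sigma}$ are bounded uniformly in $\sigma$ and $m$, and they are supported on the pairwise disjoint sets $W_{\lambda\beta_\sigma}$. Moreover,
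$$2^{-m}\sum_\sigma x_{\lambda\beta_\sigma}=x_\lambda+j_\lambda u+h_m,$$
where $h_m$ is given by the same formula as in the proof of Theorem \ref{main}, and $\|h_m-(w-x_\lambda)\|\le2^{-m}$.

Thus the averages $2^{-m}\sum_\sigma z_\sigma$ converge in norm to $w+j_\lambda u$ as $m\to\infty$, and so $|w+j_\lambda u|\le c$. The reverse inequality holds because $w+j_\lambda u\in S_\lambda$. Therefore $|\cdot|$ equals $c$ on the whole of $w+j_\lambda(B_E)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{al} I. Aharoni and J. Lindenstrauss, \emph{Uniform equivalence between Banach spaces}, Bull. Amer. Math. Soc. 84 (1978), 281--283.

\bibitem{cg} J. M. F. Castillo and M. Gonz\'alez, \emph{Three-space problems in Banach space theory}, Lecture Notes in Math. 1667, Springer, 1997.

\bibitem{cp} J. M. F. Castillo and P. L. Papini, \emph{On isomorphically polyhedral $\mathcal L_\infty$-spaces}, J. Funct. Anal. 270 (2016), 2336--2342; arXiv:1601.02035.

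\bibitem{dgz} R. Deville, G. Godefroy and V. Zizler, \emph{Smoothness and renormings in Banach spaces}, Longman, 1993.

\bibitem{edgar} G. A. Edgar, \emph{Measurability in a Banach space}, I and II, Indiana Univ. Math. J. 26 (1977), 663--677, and 28 (1979), 559--579.

\bibitem{foor} S. Ferrari, L. Oncina, J. Orihuela and M. Raja, \emph{Metrization theory and the Kadec property}, Banach J. Math. Anal. 10 (2016), 281--306.

\bibitem{gtwz} G. Godefroy, S. Troyanski, J. Whitfield and V. Zizler, \emph{Three-space problem for locally uniformly rotund renormings of Banach spaces}, Proc. Amer. Math. Soc. 94 (1985), 647--652.

\bibitem{hansell} R. W. Hansell, \emph{Descriptive sets and the topology of nonseparable Banach spaces}, Serdica Math. J. 27 (2001), 1--66.

\bibitem{haydon90} R. Haydon, \emph{A counterexample to several questions about scattered compact spaces}, Bull. London Math. Soc. 22 (1990), 261--268.

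\bibitem{haydon} R. Haydon, \emph{Trees in renorming theory}, Proc. London Math. Soc. 78 (1999), 541--584.

\bibitem{jnr1} J. E. Jayne, I. Namioka and C. A. Rogers, \emph{$\sigma$-fragmentable Banach spaces}, Mathematika 39 (1992), 161--188 and 197--215.

\bibitem{jnr2} J. E. Jayne, I. Namioka and C. A. Rogers, \emph{Topological properties of Banach spaces}, Proc. London Math. Soc. 66 (1993), 651--672.

\bibitem{mp} W. Marciszewski and R. Pol, \emph{On Banach spaces whose norm-open sets are $F_\sigma$-sets in the weak topology}, J. Math. Anal. Appl. 350 (2009), 708--722.

\bibitem{motv} A. Molt\'o, J. Orihuela, S. Troyanski and M. Valdivia, \emph{A nonlinear transfer technique for renorming}, Lecture Notes in Math. 1951, Springer, 2009.

\bibitem{oncina} L. Oncina, \emph{The JNR property and the Borel structure of a Banach space}, Serdica Math. J. 26 (2000), 13--32.

\bibitem{raja} M. Raja, \emph{Kadec norms and Borel sets in a Banach space}, Studia Math. 136 (1999), 1--16.

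\bibitem{rib} N. K. Ribarska, \emph{Three space property for $\sigma$-fragmentability}, Mathematika 45 (1998), 113--118.

\end{thebibliography}

\end{document}
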